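\documentclass[12pt,twoside,leqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\law}{\operatorname{law}}
\newcommand{\sep}{\operatorname{sep}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\begin{document}

\title{Left-orderable groups do not contain expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gromov constructed finitely generated groups whose Cayley graphs weakly contain expanders. We prove that a group with this property is never left-orderable, and has no faithful action by homeomorphisms on the line or the circle. It follows that every finitely generated left-orderable group has sublinear separation profile. The main step is a rigidity theorem which recovers a Lie group from an expanding family of measures on the order-preserving maps of an interval.
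\end{abstract}

\maketitle

\section{Introduction}

Groups which contain expanders were discovered by Gromov \cite{Gromov}, and there are now several constructions (see \cite{AD}, \cite{Sapir} and \cite{Osajda}). These groups do not embed coarsely in Hilbert space, their reduced $C^*$-algebras are not exact, and they gave the first counterexamples to the Baum--Connes conjecture with coefficients \cite{HLS}. So it matters which familiar classes of groups have such members. Linear groups do not \cite{GHW}. Groups of homeomorphisms of the circle appear in Ozawa's list of groups whose exactness was unknown \cite{OzawaICM}, and they include all countable left-orderable groups. Here we decide whether they can contain expanders. Earlier work points in two directions.

First, random groups tend not to act. Orlef proved that random groups in the density model are not left-orderable \cite{Orlef}, and Fisher and Silberman ruled out smooth volume-preserving actions of certain random groups on compact manifolds \cite{FS}. These results depend on how the relations are chosen, and they do not apply to a group about which we know only that it contains an expander.

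Second, order is compatible with expansion. A finite subgraph of the Cayley graph of an orderable group is a union of boundedly many increasing partial bijections of a totally ordered set (compare \cite{BGTT}). One might hope that graphs of this kind cannot be expanders, but Bourgain and Yehudayoff used the projective action of $\operatorname{SL}_2(\R)$ to show that they can \cite{BY}.

We prove in Theorem~\ref{main} that no left-orderable group, and no group of homeomorphisms of the line or the circle, weakly contains an expander. Thus every Lipschitz map from an expander into such a group is constant on a definite proportion of the vertices. The homeomorphisms need not be differentiable, and the expanders need not have large girth. The theorem does not assert exactness or coarse embeddability, to which there are obstructions other than expanders \cite{AT}.

The new ingredient is Theorem~\ref{rigidity}, which concerns measures on the space of continuous order-preserving surjections of $[0,1]$. It says that a measure which expands under composition with finitely many homeomorphisms lives on countably many orbits of a connected Lie group. In Theorem~\ref{limit} we produce such a measure from any sequence of expanders in a group of homeomorphisms of the interval. We then return to the finite graphs, and use the theorem of Guentner, Higson and Weinberger on linear groups \cite{GHW} to show that they collapse.

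\section{Preliminaries}

Let $X$ be a finite connected graph with at least one edge. We write $E$ for the set of ordered pairs of adjacent vertices, and $\pi$ for the probability measure $\pi(x)=\deg(x)/|E|$ on the vertices. For $C\geq 1$, we call $X$ a \emph{$C$-expander} if every $\phi:X\to\R$ satisfies
\begin{equation}\label{poincare}
\sum_{x,y\in X}|\phi(x)-\phi(y)|\,\pi(x)\pi(y)\leq\frac{C}{|E|}\sum_{(x,y)\in E}|\phi(x)-\phi(y)|.
\end{equation}
Summing over coordinates extends \eqref{poincare} to functions with values in an $\ell^1$ space. Integrating over level sets shows that it is enough to check \eqref{poincare} on indicator functions. For these it says
\begin{equation}\label{cheeger}
\pi(A)(1-\pi(A))\leq C|\partial A|/|E|,
\end{equation}
where $\partial A$ is the set of edges leaving $A$. In particular, a graph with degrees at most $d$ and Cheeger constant at least $h$ is a $(d/h)$-expander.

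Let $G$ be a group. Throughout, $S$ denotes a finite symmetric subset which contains the identity. An \emph{$S$-map} is a function $x\mapsto g_x$ from $X$ to $G$ such that $g_x^{-1}g_y\in S$ for all $(x,y)\in E$. We say that $G$ \emph{weakly contains an expander} if there exist $C$, $S$ and a sequence of $S$-maps from $C$-expanders to $G$ for which the largest $\pi$-measure of a fibre tends to $0$. When $G$ is finitely generated and the degrees are bounded, this is the usual notion \cite[\S1]{AT}, and it covers coarsely embedded expanders. We will not need a bound on the degrees.

Let $I=[0,1]$, and let $M$ be the set of continuous nondecreasing surjections $I\to I$. With the uniform metric, $M$ is a Polish space. The bijections in $M$ form a Polish group $H$, which is isomorphic to $\Homeo_+(\R)$. A countable group is left-orderable if and only if it embeds in $H$ (see \cite[\S1.1.3]{DNR}). We write composition as juxtaposition. Thus $H$ acts continuously on $M$ on both sides, and the two actions commute. The left action is free because the maps in $M$ are surjective.

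All measures are Borel measures. For $u,s\in H$ and a measure $\alpha$ on $M$, we write $u\alpha$ and $\alpha s$ for the images of $\alpha$ under $f\mapsto uf$ and $f\mapsto fs$. On $M\times M$ we use the diagonal right action. The norm of a measure is its total variation, so two probability measures are mutually singular exactly when their distance is $2$. The length of an interval $J$ is $|J|$. For disintegration of measures and the basic facts about standard Borel spaces we refer to \cite{Kechris}.

We will use three published theorems.
\begin{itemize}
\item[(MW)] A standard Borel group which carries a nonzero finite measure that is quasi-invariant under left translations has a second countable, locally compact group topology which induces its Borel structure. This is the Mackey--Weil theorem \cite[Theorem~7.1]{Mackey}.
\item[(GY)] Every locally compact group has an open subgroup $K'$ with a compact normal subgroup $N$ such that $K'/N$ is a Lie group. This is the Gleason--Yamabe theorem (see \cite{MZ}).
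\item[(A)] Every countable subgroup $\Gamma$ of a connected Lie group has property~A. That is, for every finite $T\subseteq\Gamma$ and $\epsilon>0$, there are a finite set $R\subseteq\Gamma$ and probability measures $\zeta_\gamma$ on $\Gamma$, supported in $R\gamma$, such that $\|\zeta_{t\gamma}-\zeta_\gamma\|<\epsilon$ for all $t\in T$ and $\gamma\in\Gamma$.
\end{itemize}
Statement (A) is due to Guentner, Higson and Weinberger \cite{GHW}. Indeed, they prove that countable linear groups are exact. The adjoint representation exhibits $\Gamma$ as a central extension of such a group, so $\Gamma$ is exact by \cite{KW}, and exactness gives property~A in the form above by \cite{Ozawa} and \cite{HR}.

\section{Order-preserving maps and Lie groups}

Ozawa and Popa call a measure-preserving action weakly compact if, roughly, the diagonal measure can be approximated by almost invariant couplings which are absolutely continuous \cite{OP}. Ioana showed that a weakly compact action with a suitable spectral gap on its square is compact \cite{Ioana}. Our argument in this section has the same shape. However, our measures are not invariant, and we have expansion only on $M$ itself. We compensate by using the order on $I$ to build the couplings, and by using an explicit invariant for pairs of maps.

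\begin{defn}\label{family}
Let $S\subseteq H$ and $C\geq1$. Let $(m_s)_{s\in S}$ be positive measures on $M$ whose sum $\nu$ is a probability measure. We call $(m_s)$ a \emph{$C$-expanding family} if the following conditions hold.
\begin{enumerate}
\item\label{f1} $m_ss=m_{s^{-1}}$ for all $s\in S$.
\item\label{f2} Every bounded Borel function $\phi:M\to\R$ satisfies
\[
\iint|\phi(f)-\phi(k)|\,d\nu(f)\,d\nu(k)\leq C\sum_{s\in S}\int|\phi(f)-\phi(fs)|\,dm_s(f).
\]
\item\label{f3} For each $p\in I$, the set $f^{-1}(p)$ is a single point for $\nu$-almost every $f$.
\end{enumerate}
\end{defn}

The null set in \eqref{f3} depends on $p$. So a typical $f$ may well be constant on some intervals, and $\nu$ is not assumed to live on $H$.

\begin{thm}\label{rigidity}
Let $(m_s)_{s\in S}$ be a $C$-expanding family with sum $\nu$. Then there is a subgroup $L$ of $H$, isomorphic to a connected Lie group, such that $\nu$ is carried by countably many orbits $La$ with $a\in M$.
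\end{thm}

We allow $L$ to be trivial. The proof occupies the rest of this section, and begins with coordinates on $M$. Let $p_1,p_2,\dots$ list the rational numbers in $(0,1)$. For $f,k\in M$ put
\[
\tau_i(k)=\min k^{-1}(p_i)\quad\text{and}\quad\theta_i(f,k)=f(\tau_i(k)).
\]
Since $\tau_i(k)\leq t$ if and only if $k(t)\geq p_i$, the map $\tau=(\tau_i):M\to I^\N$ is Borel and injective. Hence the $\tau_i$ generate the Borel sets of $M$. The map $\theta=(\theta_i):M\times M\to I^\N$ is Borel, and $\theta_i(f,f)=p_i$. From $\tau_i(ks)=s^{-1}(\tau_i(k))$ we get
\begin{equation}\label{invariant}
\theta(fs,ks)=\theta(f,k)\quad\text{for all }s\in H.
\end{equation}
We think of $\theta(f,k)$ as a substitute for $fk^{-1}$. To make this precise, define $\iota:H\to I^\N$ by $\iota(u)=(u(p_i))_i$. This map is continuous and injective, and so is a Borel isomorphism onto a Borel set.

\begin{lemma}\label{orbits}
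Let $f,k\in M$.
\begin{enumerate}
\item For $u\in H$, we have $\theta(f,k)=\iota(u)$ if and only if $f=uk$.
\item If $f^{-1}(\theta_i(f,k))$ and $k^{-1}(\theta_i(k,f))$ are single points for all $i$, then $f\in Hk$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $f=uk$, then $\theta_i(f,k)=u(k(\tau_i(k)))=u(p_i)$. Conversely, suppose that $\theta(f,k)=\iota(u)$, and let $t\in I$. If $k(t)<p_i$, then $t<\tau_i(k)$ and so $f(t)\leq u(p_i)$. Similarly, $k(t)>p_i$ implies $f(t)\geq u(p_i)$. By continuity of $u$ we have $f(t)=u(k(t))$.

(2) Suppose that $t<t'$ and $f(t)=f(t')$. If $k(t)<k(t')$, choose $p_i$ strictly between these two numbers. Then $\tau_i(k)\in[t,t']$, and $f^{-1}(\theta_i(f,k))$ contains $[t,t']$, contrary to the hypothesis. Thus $k(t)=k(t')$. By symmetry, $f$ and $k$ have the same fibres. So $u(k(t))=f(t)$ defines an increasing bijection $u$ of $I$, and $u\in H$.
\end{proof}

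By a \emph{weight} we mean a function on $M\times M$ of the form
\[
w(f,k)=\prod_{i\in\mathcal I}\max\Big\{0,\,1-\frac{|\theta_i(f,k)-p_i|}{\epsilon_i}\Big\},
\]
where $\mathcal I$ is a finite, possibly empty, set of indices and each $\epsilon_i>0$. For fixed $f$, the number $w(f,k)$ is a continuous function of $\tau(k)$ which equals $1$ at $\tau(f)$. So if $\alpha$ is a finite positive measure on $M$, then
\[
Z_\alpha(f):=\int w(f,k)\,d\alpha(k)
\]
is positive whenever $\tau(f)$ is in the support of $\tau_*\alpha$, and hence for $\alpha$-almost every $f$. We can therefore define a measure $P_w^\alpha$ on $M\times M$ by
\[
dP_w^\alpha(f,k)=\frac{w(f,k)}{Z_\alpha(f)}\,d\alpha(f)\,d\alpha(k).
\]
Its first marginal is $\alpha$, and \eqref{invariant} gives
\begin{equation}\label{equivariant}
P_w^{\alpha s}=P_w^\alpha s\quad\text{for all }s\in H.
\end{equation}

The next lemma is a density theorem for $M$. It rests on a feature of dimension one. If $\rho$ is any finite measure on $\R$ and $\psi\in L^1(\rho)$, then for $\rho$-almost every $t$,
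\begin{equation}\label{lebesgue}
\frac1{\rho(J)}\int_J\psi\,d\rho\to\psi(t)
\end{equation}
as $|J|\to0$ through \emph{arbitrary} open intervals $J$ containing $t$. (The usual proof by the maximal inequality works, because a finite union of intervals has a subcover of multiplicity at most two.) We call $f\in M$ \emph{regular} if $f^{-1}(p_i)$ is a single point for every $i$.

\begin{lemma}\label{density}
Let $\nu$ be a probability measure on $M$ which is carried by the regular maps. Let $\kappa$ be a Borel function from $M$ to a finite set, and let $\eta>0$. Then there is a weight $w$ such that
\[
P_w^\nu\{(f,k):\kappa(f)\neq\kappa(k)\}<\eta.
\]
\end{lemma}

\begin{proof}
For a probability measure $\alpha$ on $M$, write
\[
\err(\alpha,w)=P_w^\alpha\{(f,k):\kappa(f)\neq\kappa(k)\}.
\]
Suppose that $\alpha$ is carried by the regular maps. Fix $i$, let $\rho=(\tau_i)_*\alpha$, and let $\alpha=\int\alpha_t\,d\rho(t)$ be the disintegration over $\tau_i$. Let $w$ be a weight which does not involve the index $i$, and let $w_\epsilon$ be the weight obtained by inserting a factor with index $i$ and $\epsilon_i=\epsilon$. We claim that
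\begin{equation}\label{onestep}
\lim_{\epsilon\to0}\err(\alpha,w_\epsilon)=\int\err(\alpha_t,w)\,d\rho(t).
\end{equation}

Apply \eqref{lebesgue} to the functions $t\mapsto\int_{\{\kappa=l\}}\psi\circ\tau\,d\alpha_t$, where $l$ is a value of $\kappa$ and $\psi$ runs through a countable dense subset of $C(I^\N)$. We obtain a $\rho$-conull subset $T$ of the support of $\rho$ such that, for all $t\in T$, all $l$ and all $\psi\in C(I^\N)$,
\begin{equation}\label{weaklimit}
\frac1{\rho(J)}\int_{\{\tau_i\in J,\ \kappa=l\}}\psi\circ\tau\,d\alpha\to\int_{\{\kappa=l\}}\psi\circ\tau\,d\alpha_t
\end{equation}
as $J$ shrinks to $t$ through relatively open subintervals of $I$ containing $t$.

For $\alpha$-almost every $f$, the map $f$ is regular, the point $t:=\tau_i(f)$ belongs to $T$, and $\int w(f,k)\,d\alpha_t(k)>0$. Fix such an $f$. The sets
\[
J_\delta=\{t'\in I:|f(t')-p_i|<\delta\}
\]
are relatively open intervals containing $t$. They shrink to $t$ as $\delta\to0$, because $f$ is regular. Moreover,
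\[
w_\epsilon(f,k)=\frac1\epsilon\int_0^\epsilon w(f,k)\,1_{J_\delta}(\tau_i(k))\,d\delta.
\]
Put $c_\epsilon=\epsilon^{-1}\int_0^\epsilon\rho(J_\delta)\,d\delta>0$. Since $w(f,k)$ is a continuous function of $\tau(k)$, averaging \eqref{weaklimit} over $\delta$ gives
\[
\frac1{c_\epsilon}\int_{\{\kappa=l\}}w_\epsilon(f,k)\,d\alpha(k)\to\int_{\{\kappa=l\}}w(f,k)\,d\alpha_t(k)
\]
for every $l$. Therefore
\[
\frac{\int_{\{\kappa\neq\kappa(f)\}}w_\epsilon(f,k)\,d\alpha(k)}{\int w_\epsilon(f,k)\,d\alpha(k)}\to
\frac{\int_{\{\kappa\neq\kappa(f)\}}w(f,k)\,d\alpha_t(k)}{\int w(f,k)\,d\alpha_t(k)}.
\]
These ratios lie in $[0,1]$, and integrating over $f$ proves \eqref{onestep}.

Now let $\nu^j_f$ be the conditional measure of $\nu$ given the values $\tau_1(f),\dots,\tau_j(f)$, with $\nu^0_f=\nu$. Set
\[
D_j(w)=\int\err(\nu^j_f,w)\,d\nu(f).
\]
For the empty weight $1$, the martingale convergence theorem gives
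\[
D_n(1)=\int\Big(1-\sum_l\nu^n_f(\kappa^{-1}(l))^2\Big)\,d\nu(f)\to0.
\]
Fix $n$ such that $D_n(1)<\eta$. Suppose that $1\leq j\leq n$, and that $w$ is a weight involving only indices greater than $j$ with $D_j(w)<\eta$. Apply \eqref{onestep} with $i=j$ to almost every $\nu_f^{j-1}$ and integrate over $f$. This gives $D_{j-1}(w_\epsilon)\to D_j(w)$, so $D_{j-1}(w_\epsilon)<\eta$ for small $\epsilon$. After $n$ such steps we have a weight $w$ with $\err(\nu,w)=D_0(w)<\eta$.
\end{proof}

From now on we fix a $C$-expanding family $(m_s)$ with sum $\nu$, and Borel densities $d_s=dm_s/d\nu$ with values in $[0,1]$. For a measure $\Pi$ on $M\times M$, we write $d_s\Pi$ for the measure with density $(f,k)\mapsto d_s(f)$ with respect to $\Pi$. We have no control over the second marginal of $P_w^\nu$, and our next task is to replace this measure by a symmetric one.

\begin{lemma}\label{coupling}
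For every $\eta>0$ there is a probability measure $\Pi$ on $M\times M$ such that
\begin{enumerate}
\item $\Pi$ is invariant under the flip, and both marginals are $\nu$;
\item $\Pi$ is absolutely continuous with respect to $\nu\otimes\nu$;
\item $\sum_{s\in S}\|(d_s\Pi)s-d_{s^{-1}}\Pi\|<\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ be a finite positive measure on $M\times M$, with disintegration $P=\int P_z\otimes\delta_z\,d\beta(z)$ over its second marginal $\beta$. Define
\[
Q(P)=\int P_z\otimes P_z\,d\beta(z).
\]
Then $Q(P)$ is flip-invariant, and both of its marginals equal the first marginal of $P$. Also $Q(Ps)=Q(P)s$ for $s\in H$. If $P\ll\nu\otimes\nu$, then $P_z\ll\nu$ for $\beta$-almost every $z$, and hence $Q(P)\ll\nu\otimes\nu$.

We will need the estimate
\begin{equation}\label{lipschitz}
\|Q(P)-Q(P')\|\leq3\|P-P'\|.
\end{equation}
To see this, disintegrate $P$ and $P'$ over the sum of their second marginals. The fibre measures $a$ are then finite positive measures, and $Q$ replaces each of them by $a\otimes\hat a$, where $\hat a=a/\|a\|$ and $\hat0=0$. For nonzero $a$ and $b$ we have
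\[
\|b\|\,\|\hat a-\hat b\|\leq\big|\|b\|-\|a\|\big|+\|a-b\|\leq2\|a-b\|,
\]
and therefore
\[
\|a\otimes\hat a-b\otimes\hat b\|\leq\|a-b\|+\|b\|\,\|\hat a-\hat b\|\leq3\|a-b\|.
\]
The resulting bound is trivial if $a$ or $b$ is zero. Integrating it gives \eqref{lipschitz}.

Now let $w$ be a weight, and take $P=P_w^\nu$ and $\Pi=Q(P)$. Then (1) and (2) hold. For $s\in S$ put
\[
\eta_s=\int|d_s(f)-d_s(z)|\,dP(f,z).
\]
Fix $s$, and define $P'$ by $dP'(f,z)=d_s(z)\,dP(f,z)$. The first marginal of $P'$ is $\bar d\nu$, where $\bar d=Z_{m_s}/Z_\nu$. By definition, $P_w^{m_s}$ has density $d_s(f)/\bar d(f)$ with respect to $P'$. Since $\bar d(f)$ is the conditional expectation of $d_s(z)$ given $f$,
\[
\|P_w^{m_s}-P'\|\leq\int|d_s-\bar d|\,d\nu\leq\eta_s.
\]
On the other hand, $Q(P')=\int d_s(z)\,P_z\otimes P_z\,d\beta(z)$, and hence
\[
\|Q(P')-d_s\Pi\|\leq\iint|d_s(z)-d_s(f)|\,dP_z(f)\,d\beta(z)=\eta_s.
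\]
Together with \eqref{lipschitz}, these give $\|Q(P_w^{m_s})-d_s\Pi\|\leq4\eta_s$.

By \eqref{equivariant} and Definition~\ref{family}\eqref{f1}, we have $Q(P_w^{m_s})s=Q(P_w^{m_{s^{-1}}})$. So the sum in (3) is at most $8\sum_s\eta_s$. To make this small, take a finite Borel partition of $M$ on whose pieces every $d_s$ has small oscillation, and choose $w$ by Lemma~\ref{density}. That lemma applies because of Definition~\ref{family}\eqref{f3}.
\end{proof}

We have not yet used expansion. It forces the relative position of a $\Pi$-random pair to be nearly independent of each member of the pair.

\begin{prop}\label{symmetries}
Let $U=\{u\in H:\|u\nu-\nu\|<2\}$. Then
\[
(\nu\otimes\nu)\{(f,k):f\in Uk\}>0.
\]
\end{prop}

\begin{proof}
The function $u\mapsto\|u\nu-\nu\|$ is lower semicontinuous, so $U$ is Borel. By Lemma~\ref{orbits}(1), the set in the statement is the Borel set $\theta^{-1}(\iota(U))$.

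Take $\Pi$ from Lemma~\ref{coupling} with $\eta=1/(4C)$, and regard $(f,k)$ as a random pair with law $\Pi$. Let $\Omega=I^\N\times I^\N$, and put
\[
\omega=(\theta(f,k),\theta(k,f))\in\Omega.
\]
Let $F(f)$ be the conditional law of $\omega$ given $f$, and let $\lambda=\int F(f)\,d\nu(f)$ be the law of $\omega$.

The map $(f,k)\mapsto(f,\omega)$ takes $d_{s^{-1}}\Pi$ to $\int\delta_f\otimes F(f)\,dm_{s^{-1}}(f)$. By \eqref{invariant} and Definition~\ref{family}\eqref{f1}, it takes $(d_s\Pi)s$ to $\int\delta_f\otimes F(fs^{-1})\,dm_{s^{-1}}(f)$. Taking images does not increase total variation. So Lemma~\ref{coupling}(3), with $s$ replaced by $s^{-1}$, gives
\[
\sum_{s\in S}\int\|F(f)-F(fs)\|\,dm_s(f)<\frac1{4C}.
\]
Apply Definition~\ref{family}\eqref{f2} to the functions $f\mapsto F(f)(B)$, and sum over the sets $B$ in a finite Borel partition of $\Omega$. Letting the partition increase through a generating sequence, we find that
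\[
\iint\|F(f)-F(f')\|\,d\nu(f)\,d\nu(f')<\tfrac14.
\]
By convexity, $\int\|F(f)-\lambda\|\,d\nu(f)<\frac14$. This is the first of the inequalities
\begin{equation}\label{independent}
\|\law(f,\omega)-\nu\otimes\lambda\|<\tfrac14,\qquad\|\law(k,\omega)-\nu\otimes\lambda\|<\tfrac14.
\end{equation}
The flip preserves $\Pi$ and exchanges the two components of $\omega$. So $\lambda$ is invariant under this exchange, and the second inequality follows from the first.

The length of $f^{-1}(p)$ is an upper semicontinuous function of $(f,p)$. Thus the set of $(f,(a,b))\in M\times\Omega$ for which every $f^{-1}(a_i)$ is a single point is Borel. It is $(\nu\otimes\lambda)$-conull by Definition~\ref{family}\eqref{f3} and Fubini's theorem, and the same is true with $b$ in place of $a$. So by \eqref{independent}, the hypothesis of Lemma~\ref{orbits}(2) holds with probability greater than $\frac12$. Consequently the set $\Omega_0=\iota(H)\times I^\N$ has $\lambda(\Omega_0)>\frac12$.

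For $\omega\in\Omega_0$, let $u_\omega\in H$ be the element such that $\iota(u_\omega)$ is the first component of $\omega$. Let $\alpha_\omega$ and $\beta_\omega$ be the conditional laws of $f$ and $k$ given $\omega$. Lemma~\ref{orbits}(1) shows that $\alpha_\omega=u_\omega\beta_\omega$ for $\lambda$-almost every $\omega\in\Omega_0$. Using \eqref{independent} again,
\[
\int_{\Omega_0}\|u_\omega\nu-\nu\|\,d\lambda(\omega)\leq\int\big(\|\nu-\beta_\omega\|+\|\alpha_\omega-\nu\|\big)\,d\lambda(\omega)<\tfrac12<2\lambda(\Omega_0).
\]
Hence $u_\omega\in U$ on a set of positive $\lambda$-measure. In other words, $\Pi\{f\in Uk\}>0$. The result follows because $\Pi\ll\nu\otimes\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigidity}]
Let $G$ be the countable group generated by $S$. Choose positive numbers $c_g$ with sum $1$, and put $\mu=\sum_{g\in G}c_g\,\nu g$. Then $\nu\ll\mu$, and $\mu$ is quasi-invariant under the right action of $G$. If a Borel set $A$ is $G$-invariant, then Definition~\ref{family}\eqref{f2} applied to $1_A$ shows that $\nu(A)\in\{0,1\}$, and $\mu(A)=\nu(A)$. Thus $\mu$ is ergodic.

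The left and right actions commute, so $u\mu$ is also quasi-invariant and ergodic for every $u\in H$. Two ergodic quasi-invariant measures for a countable group are either equivalent or mutually singular. Therefore
\[
K:=\{u\in H:u\mu\text{ is equivalent to }\mu\}=\{u\in H:\|u\mu-\mu\|<2\}.
\]
The first description shows that $K$ is a group. The second shows that $K$ is Borel and contains the set $U$ of Proposition~\ref{symmetries}. So by that proposition there exists $k\in M$ with $\mu(Kk)>0$.

The map $u\mapsto uk$ is continuous and injective, and hence is a Borel isomorphism of $K$ onto $Kk$. Pulling back $\mu$ gives a nonzero finite measure on $K$ which is quasi-invariant under left translations. We give $K$ the second countable, locally compact topology provided by (MW). The inclusion $K\to H$ is then a Borel homomorphism between Polish groups, and so is continuous.

Every compact subgroup of $H$ is trivial: each of its orbits in $I$ is compact, and the maximum of an orbit is fixed, so each orbit is a point. Thus $K$ has no nontrivial compact subgroup, and by (GY) it has an open subgroup which is a Lie group. Let $L$ be the identity component of that subgroup. Then $L$ is open in $K$, and hence has countable index. The Borel set $KkG$ is therefore a countable union of $L$-orbits. It is $G$-invariant and has positive measure, so it carries $\mu$ and $\nu$.
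\end{proof}

\section{Limits of expanders}

Multiplying an $S$-map on the left by a constant gives another $S$-map with the same fibres. In $H$ there is a natural choice of constant, because $H$ is convex. Let $x\mapsto g_x$ be an $S$-map from a $C$-expander $X$ to $H$, and define
\begin{equation}\label{normalise}
v=\sum_{x\in X}\pi(x)g_x^{-1}\in H\quad\text{and}\quad f_x=vg_x.
\end{equation}
The average of the maps $f_x^{-1}=g_x^{-1}v^{-1}$ is the identity. Hence
\begin{equation}\label{mean}
\sum_{x\in X}\pi(x)\,|f_x^{-1}(J)|=|J|\quad\text{for every interval }J\subseteq I.
\end{equation}
The \emph{edge measures} of the $S$-map are the measures
\[
m_s^X=\frac1{|E|}\sum_{(x,y)\in E,\ g_x^{-1}g_y=s}\delta_{f_x}\qquad(s\in S)
\]
on $M$. Their sum is $\nu^X=\sum_x\pi(x)\delta_{f_x}$.

\begin{thm}\label{limit}
Let $S\subseteq H$ and $C\geq1$, and suppose that we have $S$-maps from $C$-expanders $X_n$ to $H$. Then, along a subsequence, the edge measures $(m_s^{X_n})_{s\in S}$ converge weakly to a $C$-expanding family.
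\end{thm}

The work lies in the following equicontinuity estimate. We make no such claim for the inverses $f_x^{-1}$, and this is why Theorem~\ref{rigidity} had to be proved on $M$ rather than on $H$.

\begin{lemma}\label{tight}
Let $S\subseteq H$, $C\geq1$, $N\in\N$ and $\epsilon>0$. Then there exists $\delta>0$ with the following property. For every $S$-map from a $C$-expander to $H$, all vertices $y$ outside a set of $\pi$-measure at most $\epsilon$ satisfy
\[
|t-t'|<\delta\ \Longrightarrow\ |f_y(t)-f_y(t')|\leq2/N.
\]
\end{lemma}

\begin{proof}
Divide $I$ into $N$ closed intervals of length $1/N$, and let $J$ be one of them. Put
\[
A=\{x:|f_x^{-1}(J)|\geq1/(2N)\}.
\]
All lengths are at most $1$, so \eqref{mean} gives $\pi(A)\geq1/(2N)$. By \eqref{cheeger}, adding its neighbours to a set of measure $a$ increases the measure by at least $a(1-a)/C$. So there is an integer $r$, depending only on $C$, $N$ and $\epsilon$, such that the $r$-neighbourhood of $A$ has measure at least $1-\epsilon/N$.

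Since $S^r$ is a finite set of homeomorphisms, there exists $\delta>0$ such that $|g^{-1}(J')|\geq\delta$ for all $g\in S^r$ and all intervals $J'$ with $|J'|\geq1/(2N)$. If $y$ is within distance $r$ of $x\in A$, then $f_y=f_xg$ for some $g\in S^r$, and so
\[
|f_y^{-1}(J)|=|g^{-1}(f_x^{-1}(J))|\geq\delta.
\]
Outside a set of measure at most $\epsilon$, this holds for all $N$ intervals $J$ at once. For such $y$, the image under $f_y$ of an interval shorter than $\delta$ contains none of these intervals, and so has length at most $2/N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{limit}]
Fix $\epsilon>0$, and apply Lemma~\ref{tight} for every $N\geq1$ with $2^{-N}\epsilon$ in place of $\epsilon$. By the Arzel\`a--Ascoli theorem, there is a compact subset of $M$ whose $\nu^{X_n}$-measure is at least $1-\epsilon$ for all $n$. So by Prokhorov's theorem we may assume that each $m_s^{X_n}$ converges weakly to a measure $m_s$, and that $\nu=\sum_sm_s$ is a probability measure. We check the conditions of Definition~\ref{family}.

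Reversing edges shows that $m_s^{X_n}s=m_{s^{-1}}^{X_n}$. Since $f\mapsto fs$ is continuous, \eqref{f1} follows.

If $\phi$ is bounded and continuous, then \eqref{f2} is the limit of \eqref{poincare} for the functions $x\mapsto\phi(f_x)$. Both sides of \eqref{f2} are continuous in $\phi$ for the norm of $L^1(\nu)$, because $\sum_sm_s=\nu=\sum_sm_ss$. So \eqref{f2} holds for all bounded Borel $\phi$.

For \eqref{f3}, let $p\in I$ and $J=(p-\delta,p+\delta)\cap I$. By Fatou's lemma, $f\mapsto|f^{-1}(J)|$ is lower semicontinuous on $M$. So \eqref{mean} gives
\[
\int|f^{-1}(p)|\,d\nu(f)\leq\liminf_n\int|f^{-1}(J)|\,d\nu^{X_n}(f)\leq2\delta.
\]
As $\delta$ is arbitrary, the nonempty interval $f^{-1}(p)$ is a point for $\nu$-almost every $f$.
\end{proof}

\section{Expanders in left-orderable groups}

We come now to our main result.

\begin{thm}\label{main}
Let $G$ be a left-orderable group, or a group of homeomorphisms of the line or the circle. For every finite symmetric set $S\subseteq G$ containing the identity and every $C\geq1$, there exists $c>0$ such that every $S$-map from a $C$-expander to $G$ has a fibre of $\pi$-measure at least $c$. In other words, $G$ does not weakly contain an expander.
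\end{thm}

The essential case is $G=H$. Theorems~\ref{limit} and~\ref{rigidity} give a Lie group $L$, but the elements of $S$ need not belong to $L$, and the maps $f_x$ need not lie in the orbits which carry $\nu$. We will use those orbits only to colour the vertices, in such a way that most edges determine an element of $L$. Property~A then enters through the following lemma.

\begin{lemma}\label{propertyA}
Let $L$ be a subgroup of $H$ which is isomorphic to a connected Lie group. Let $T\subseteq L$ be finite and let $\epsilon>0$. Then there are a finite set $R\subseteq L$ and probability measures $\xi_b$, for $b\in M$, such that $\xi_b$ is supported in $Rb$ and $\|\xi_{tb}-\xi_b\|<\epsilon$ for all $t\in T$ and $b\in M$.
\end{lemma}

\begin{proof}
Apply (A) to the group $\Gamma$ generated by $T$. Choose a point $b_0$ in each $\Gamma$-orbit in $M$, and let $\xi_{\gamma b_0}$ be the image of $\zeta_\gamma$ under $\gamma'\mapsto\gamma'b_0$. This is well defined because the left action is free.
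\end{proof}

No measurability in $b$ is needed, since we only use finitely many $\xi_b$ at a time.

\begin{prop}\label{interval}
The group $H$ does not weakly contain an expander.
\end{prop}

\begin{proof}
Suppose that we have $S$-maps from $C$-expanders $X_n$ to $H$. We will find $c>0$ such that infinitely many of them have a fibre of measure at least $c$. By Theorem~\ref{limit}, we may assume that the edge measures converge to a $C$-expanding family $(m_s)$ with sum $\nu$. Let $L$ be as in Theorem~\ref{rigidity}, and put $\epsilon=1/(5C)$. We first make several choices which do not depend on $n$.

The Borel sets with $\nu$-null boundary form an algebra which generates the Borel sets, so they approximate every Borel set in $\nu$-measure. Also, finitely many $L$-orbits carry almost all of the mass of $\nu$. Hence there are $a_1,\dots,a_N\in M$, and a partition of $M$ into Borel sets $A_1,\dots,A_N$ with $\nu$-null boundaries, such that
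\[
W:=\bigcup_{j=1}^N(A_j\setminus La_j)\quad\text{satisfies}\quad\nu(W)<\epsilon.
\]
Let
\[
T=\{t\in L:a_is=ta_j\text{ for some }s\in S\text{ and }i,j\leq N\}.
\]
This set is symmetric, and it is finite because the left action is free. Take $R$ and $\xi$ from Lemma~\ref{propertyA}, and put
\[
c=\frac1{4N|R|^2}.
\]
For each $j$ such that $a_j\notin H$, choose $q_j\in I$ for which the interval $J_j=a_j^{-1}(q_j)$ has positive length.

Next we estimate two exceptional sets. Call a triple $(i,s,j)$ \emph{bad} if $a_is\notin La_j$. For $s\in S$, let $B_s$ be the union of the sets $A_i\cap A_js^{-1}$ over the bad triples $(i,s,j)$. If $f\in A_i\cap A_js^{-1}$ and neither $f$ nor $fs$ is in $W$, then $f\in La_i$ and $fs\in La_j$, so $(i,s,j)$ is not bad. Thus $B_s\subseteq W\cup Ws^{-1}$, and Definition~\ref{family}\eqref{f1} gives
\[
\sum_sm_s(B_s)\leq2\nu(W)<2\epsilon.
\]
The boundary of $B_s$ is $m_s$-null, because $m_s\leq\nu$ and $m_ss\leq\nu$. The second exceptional set is the closed set
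\[
V=\bigcup_{j:\,a_j\notin H}\big\{f\in\overline{A_j}:|f(J_j)|\geq c|J_j|\big\}.
\]
Every element of $La_j$ is constant on $J_j$, so $\nu(V)\leq\nu(W)<\frac14$. By weak convergence, for all large $n$ we have
\begin{equation}\label{large}
\sum_sm_s^{X_n}(B_s)<2\epsilon\quad\text{and}\quad\nu^{X_n}(V)<\tfrac14.
\end{equation}

Fix such an $n$. Write $x\mapsto g_x$ for the $S$-map on $X_n$, and let $v$ and $f_x$ be as in \eqref{normalise}. Define the colour $j(x)$ by $f_x\in A_{j(x)}$, and put
\[
b_x=a_{j(x)}g_x^{-1}\in M.
\]
Let $(x,y)\in E$ and $s=g_x^{-1}g_y$. If $(j(x),s,j(y))$ is not bad, then $a_{j(x)}s=ta_{j(y)}$ for some $t\in T$, and
\[
b_x=a_{j(x)}sg_y^{-1}=ta_{j(y)}g_y^{-1}=tb_y.
\]
In that case $\|\xi_{b_x}-\xi_{b_y}\|<\epsilon$. By \eqref{large}, the remaining pairs make up a proportion less than $2\epsilon$ of $E$. So the $\ell^1$-valued form of \eqref{poincare} gives
\[
\sum_{x,y}\|\xi_{b_x}-\xi_{b_y}\|\,\pi(x)\pi(y)\leq C(\epsilon+4\epsilon)=1.
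\]
Hence there is a vertex $x_0$ such that $\|\xi_{b_{x_0}}-\xi_{b_y}\|<2$ for all $y$ in a set of measure at least $\frac12$. For these $y$ the two supports meet, and so $b_y\in R^{-1}Rb_{x_0}$. By \eqref{large}, discarding the $y$ with $f_y\in V$ leaves a set of measure at least $\frac14$. On this set the pair $(j(y),b_y)$ takes at most $N|R|^2$ values. Thus there are a set $Y$ with $\pi(Y)\geq c$, an index $j$ and a map $b\in M$ such that
\begin{equation}\label{constant}
f_y\in A_j\setminus V\quad\text{and}\quad bg_y=a_j\quad\text{for all }y\in Y.
\end{equation}

We claim that $a_j\in H$. Suppose not, and let $J$ be the interval $b^{-1}(q_j)$. By \eqref{constant}, we have $g_y^{-1}(J)=J_j$ for every $y\in Y$. So for $y\in Y$, the definition of $v$ gives
\[
|f_y(J_j)|=|v(J)|=\sum_x\pi(x)\,|g_x^{-1}(J)|\geq\pi(Y)|J_j|\geq c|J_j|.
\]
This puts $f_y$ in $V$, contradicting \eqref{constant}, and the claim follows. Now $b=a_jg_y^{-1}$ belongs to $H$, and $g_y=b^{-1}a_j$ for all $y\in Y$. So the $S$-map on $X_n$ has a fibre of measure at least $c$.
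\end{proof}

To deal with homeomorphisms which reverse orientation, we record a simple observation.

\begin{lemma}\label{index}
If $G$ weakly contains an expander, then so does every subgroup $G_0$ of finite index.
\end{lemma}

\begin{proof}
Let $D$ be a set of representatives for $G_0\backslash G$. Given an $S$-map to $G$, write $g_x=g'_xd_x$ with $g'_x\in G_0$ and $d_x\in D$. Then $x\mapsto g'_x$ is an $S'$-map for $S'=DSD^{-1}\cap G_0$, and each of its fibres is a union of at most $|D|$ fibres of the original map.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
First suppose that $G$ is left-orderable. Our graphs are connected, so after a left translation any $S$-map takes values in the subgroup generated by $S$. This subgroup is countable and left-orderable, and hence embeds in $H$. So Proposition~\ref{interval} applies.

Homeomorphisms of the line extend to its one-point compactification. By Lemma~\ref{index}, it therefore remains to treat $G=\Homeo_+(\R/\Z)$. Given an $S$-map to this group, let $\tilde g_x\in\Homeo_+(\R)$ be the unique lift of $g_x$ such that $\tilde g_x^{-1}(0)\in[0,1)$. Let $\tilde S$ be the set of lifts of elements of $S$ which send some point of $[0,1)$ into $[0,1)$. Then $\tilde S$ is finite and symmetric, and contains the identity. For $(x,y)\in E$, the map $\tilde g_x^{-1}\tilde g_y$ sends $\tilde g_y^{-1}(0)$ to $\tilde g_x^{-1}(0)$, and so belongs to $\tilde S$. Thus $x\mapsto\tilde g_x$ is an $\tilde S$-map to $\Homeo_+(\R)\cong H$ with the same fibres as $x\mapsto g_x$, and Proposition~\ref{interval} applies again.
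\end{proof}

\begin{example}
Gromov's monster groups \cite{Gromov}, \cite{AD} weakly contain expanders. So do Osajda's groups with isometrically embedded expanders \cite{Osajda}, and the fundamental groups of the closed aspherical manifolds constructed by Sapir \cite{Sapir}. By Theorem~\ref{main} and Lemma~\ref{index}, no finite-index subgroup of any of these groups is left-orderable or acts faithfully on the circle by homeomorphisms. This holds whichever expander and whichever labelling are used in the construction.
\end{example}

\begin{example}
The separation profile of a graph was introduced in \cite{BST}. Its value $\sep(n)$ is the least integer $m$ such that every subgraph with $n'\leq n$ vertices can be cut into components of size at most $n'/2$ by deleting at most $m$ vertices. Hume proved that $\sep(n)/n\to0$ unless the graph contains an expander as a subgraph \cite[Theorem~1.3]{Hume}. So Theorem~\ref{main} implies that $\sep(n)=o(n)$ for the Cayley graph of every finitely generated left-orderable group, and of every finitely generated group of homeomorphisms of the circle.
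\end{example}

\end{document}
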